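\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
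\newcommand{\tC}{\mathsf{C}}
\newcommand{\tD}{\mathsf{D}}
\newcommand{\tE}{\mathsf{E}}
\newcommand{\tF}{\mathsf{F}}
\newcommand{\tG}{\mathsf{G}}
\renewcommand{\epsilon}{\varepsilon}

\title[Galois groups in simple Lie algebras]{Galois groups in simple Lie algebras\\ and the van der Waerden problem for Weyl groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A typical integral element of a split simple Lie algebra has a characteristic polynomial whose Galois group is the Weyl group. We show that, among elements of norm at most $H$, the proportion with a smaller group is $H^{-\sigma+o(1)}$. Here $\sigma$ is the rank in the classical types, and is $3,8,14,24,44$ in types $\tG_2,\tF_4,\tE_6,\tE_7,\tE_8$. When the invariants are counted instead of the elements, we obtain the exact order of magnitude, which solves van der Waerden's problem for every Weyl group. In type $\tE_8$, almost all of the exceptional Galois groups normalize the Witting complex reflection group. The upper bounds use the recently proved uniform Bombieri--Lang theorem.
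\end{abstract}

\maketitle

\section{Introduction}

Van der Waerden \cite{vdW} asked how often an integer polynomial of degree $n$ and height at most $H$ fails to have Galois group $S_n$. Bhargava \cite{Bh} showed that the proportion has order $H^{-1}$ for $n\ge3$, the same as for reducible polynomials. Ben-Porath \cite{BP} has since shown, using the uniform Bombieri--Lang theorem \cite{Alp}, that irreducible exceptions are far rarer. For reciprocal polynomials the generic group is $S_2\wr S_n$. There Anderson, Bertelli and O'Dorney \cite{ABO} found the order $H^{-1}\log H$, with a subgroup of index $2$ responsible, and O'Dorney \cite{OD} refined this to an asymptotic formula.

Both $S_n$ and $S_2\wr S_n$ are Weyl groups. As is pointed out in \cite{ABO}, these results belong with a general principle: the splitting field of a random element of a split reductive group has the Weyl group as its Galois group \cite{JKZ,GN}. The quantitative forms of the principle in those papers come from the large sieve. In a Lie algebra the large sieve bounds the exceptional proportion by $O(H^{-1/2}\log H)$, whatever the type \cite{Co}. For $n\times n$ matrices, Anderson and O'Dorney \cite{AO} conjecture that the true proportion is of order $H^{1-n}\log H$. Browning, Gundlach and Sawin \cite{BGS} count matrices with a given characteristic polynomial, and in their application to this problem they bound the contribution of the primitive groups by $O(H^{-1+\epsilon})$. In this paper we find the true exponent for every split simple Lie algebra.

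Let $\g$ be the Lie algebra of a simply connected simple Chevalley group $\GG$ over $\ZZ$. Let $r$ be its rank, $N$ its number of positive roots, and $W$ its Weyl group. Fix a norm on $\g(\RR)$. If $X\in\g(\QQ)$ is regular semisimple, the Galois group $G_X$ of the characteristic polynomial of $\ad X$ is a subgroup of $W$, defined up to conjugacy. Any other faithful representation gives the same group. Define $\sigma$ by the following table.
\[
\begin{array}{c|cccccc}
\text{type}&\tA_r,\ \tB_r,\ \tC_r,\ \tD_r&\tG_2&\tF_4&\tE_6&\tE_7&\tE_8\\ \hline
\sigma& r&3&8&14&24&44
\end{array}
\]

\begin{theorem}\label{thm:main}
Let $\E_\g(H)$ be the number of regular semisimple $X\in\g(\ZZ)$ with $\|X\|\le H$ and $G_X\ne W$. Then
\[
\E_\g(H)=H^{\dim\g-\sigma+o(1)}.
\]
\end{theorem}

Let $P_1,\dots,P_r$ be basic invariants of $\g$ with integer coefficients, of degrees $d_1\le\dots\le d_r$, and put $\chi=(P_1,\dots,P_r)$. The group $G_X$ depends only on $b=\chi(X)$, so we also denote it by $G_b$. Call $b$ \emph{regular} if $\chi^{-1}(b)$ consists of regular semisimple elements, and put $\Ht b=\max_i|b_i|^{1/d_i}$. There are $\asymp H^{N+r}$ points $b\in\ZZ^r$ of height at most $H$.

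\begin{theorem}\label{thm:W}
Let $\E_W(H)$ be the number of regular $b\in\ZZ^r$ with $\Ht b\le H$ and $G_b\neq W$. Then
\[
\E_W(H)\asymp H^{N+r-\sigma}.
\]
In type $\tE_8$ we have $\E_W(H)=16H^{84}+O(H^{84-1/6+\epsilon})$, and the main term counts the $b$ whose coordinates of degrees $2,8,14,20$ vanish.
\end{theorem}

\begin{rem}
Throughout, $H\to\infty$. Implied constants may depend on $\g$, on $\epsilon>0$, and on other fixed data such as the norm, but never on $b$ or $H$. The coefficients of the $P_i$ do not matter, since $G_X$ is unchanged when $X$ is rescaled.
\end{rem}

The source of the exceptions depends on the type.
\begin{itemize}
\item In type $\tA$ the exponent is attained by matrices with a rational eigenvalue, as predicted in \cite{AO}.
\item For Hamiltonian matrices $X\in\mathfrak{sp}_{2r}(\ZZ)$ with $r\ge3$, almost all exceptions have $(-1)^r\det X$ equal to a square. Their Galois group is the subgroup of index $2$ found in \cite{ABO}. Here it outweighs the reducible case by a power of $H$, rather than by a logarithm.
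\item In types $\tD_r,\tE_6,\tE_7,\tE_8$, subgroups generated by reflections would give the exponents $2r-2,16,27,56$. All four are wrong. In $\tE_8$, all but a proportion $O(H^{-1/6+\epsilon})$ of the exceptional $X$ are isotropic for the Killing form and have $G_X$ inside a subgroup of index $2240$. This subgroup is the normalizer of the Witting group, number $32$ in the Shephard--Todd list.
\end{itemize}

\begin{rem}
The upper bounds depend on the uniform Bombieri--Lang theorem of Alp\"oge et al.\ \cite{Alp}, whose proof is at present a formal one in Lean (see \cite[Theorem 2.16 and Remark 2.17]{BP}). We use it only through Theorem \ref{thm:BL} below. The lower bounds, and the two estimates for a single orbit in Propositions \ref{prop:upper} and \ref{prop:lower}, do not depend on it. We do not treat the corresponding problem for the group $\GG(\ZZ)$.
\end{rem}

Section \ref{sec:inv} collects elementary bounds, and Section \ref{sec:groups} lists the subgroups to be considered. Section \ref{sec:families} constructs the families that attain the exponent. In Section \ref{sec:forms} we bound Galois groups with few reflections by means of differential forms. The method there is that of Ben-Porath for $S_n$: products of roots, contractions of the volume form, and auxiliary variables all appear in \cite{BP}. We adapt them to weighted heights and arbitrary root systems, and we interpolate between his two constructions. Section \ref{sec:types} completes the proof of Theorem \ref{thm:W}; in type $\tE_8$ this requires an analysis of a case of equality. In Section \ref{sec:elements} we pass from invariants to elements. The main difficulty is the lower bound. The exceptional $b$ form a thin set, so it must be proved for individual $b$, and this amounts to showing that an adelic torus orbit does not escape into the cusp.

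\section{Invariant polynomials}\label{sec:inv}

Let $V\subset\g_\QQ$ be the split Cartan subalgebra, $\Phi$ the root system, and $\delta=\prod_{\alpha>0}\alpha$. The map $\chi$ identifies $V/W$ with $\Af^r$. Choose $\Delta\in\ZZ[b]$ with $\Delta\circ\chi$ a nonzero multiple of $\delta^2$ on $V$. Then $b$ is regular exactly when $\Delta(b)\neq0$. In that case $W$ acts simply transitively on the points $x\in V(\overline\QQ)$ above $b$. For rational $b$, the Galois conjugates of $x$ form the set $G_bx$.

We have $\sum(d_i-1)=N$. In the exceptional types the degrees are as follows.
\[
\begin{array}{c|l|c}
&\text{degrees}&N\\ \hline
\tG_2&2,6&6\\
\tF_4&2,6,8,12&24\\
\tE_6&2,5,6,8,9,12&36\\
\tE_7&2,6,8,10,12,14,18&63\\
\tE_8&2,8,12,14,18,20,24,30&120
\end{array}
\]

\begin{defn}
For a finite group $\Gamma\subset\GL(V)$, let $\E(\Gamma;H)$ be the number of regular $b\in\ZZ^r$ with $\Ht b\le H$ such that, for some $x$ above $b$, all Galois conjugates of $x$ lie in $\Gamma x$. We say that $\Gamma$ \emph{has exponent at most $a$} if $\E(\Gamma;H)\ll H^a$.
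\end{defn}

For $\Gamma\subseteq W$, the condition says that $G_b$ is conjugate to a subgroup of $\Gamma$. Equivalently, $b$ lifts to a rational point of $V/\Gamma$.

Let $Q\in\QQ[V]$ be homogeneous of degree $e$. Since $Q$ is integral over $\QQ[P_1,\dots,P_r]$, a fixed multiple of $Q(x)$ is an algebraic integer all of whose conjugates are $O(H^e)$. We use this without further comment.

\begin{lemma}\label{lem:param}
Suppose that $\QQ[V]^\Gamma$ has a homogeneous system of parameters whose degrees sum to $s$. Then $\Gamma$ has exponent at most $s$. In particular, a reflection group with $N'$ reflections has exponent at most $N'+r$.
\end{lemma}
\begin{proof}
The parameters take rational values at $x$. There are $O(H^s)$ choices for these values, and each leaves $O(1)$ choices for $x$.
\end{proof}

If $\Gamma$ has a system of parameters with degree sum $s$, then $\Gamma\wr S_l$ has one with degree sum $sl(l+1)/2$. Indeed, one takes the elementary symmetric functions of the $l$ copies of each parameter.

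\begin{lemma}\label{lem:two}
Suppose that $\Gamma$ contains with index $2$ a reflection group $\Gamma_0$. Choose the basic invariants of $\Gamma_0$ to be even or odd under $\Gamma/\Gamma_0$. Let $e_+$ and $e_-$ be the sums of the degrees of the even and of the odd ones, and let $o$ be the largest degree of an odd one. Then
\[
\E(\Gamma;H)\ll H^{e_+}\bigl(H^{e_-}\log H+H^{2o}\bigr).
\]
In particular, $\Gamma$ has exponent at most the sum of the degrees of $\Gamma_0$ plus the largest of them.
\end{lemma}
\begin{proof}
Up to fixed denominators, the even invariants of $x$ are integers, and the odd ones are integer multiples of a single $\sqrt d$, with $d\ll H^{2o}$ squarefree. If the odd degrees are $o_j$, this gives the bound
\[
H^{e_+}\sum_{0<|d|\ll H^{2o}}\ \prod_j\bigl(1+H^{o_j}|d|^{-1/2}\bigr).
\]
Expand the product. Terms with at most one factor $|d|^{-1/2}$ contribute $O(H^{2o})$ to the sum, and the others contribute $O(H^{e_-}\log H)$.
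\end{proof}

\begin{lemma}\label{lem:triples}
Consider pairs $u,u'$ of triples of algebraic integers, each with sum zero, such that every Galois automorphism acts on $u$ and $u'$ by a common permutation. The number of such pairs with $u_i\ll H^p$ and $u_i'\ll H^q$ is
\[
\ll H^{5p+2q}+H^{p+3q}+H^{5q}.
\]
\end{lemma}
\begin{proof}
There are $O(H^{5p})$ choices for $\prod(t-u_i)$. If the $u_i$ are distinct, then $u'$ is an integral element of trace zero in the cubic algebra that they define. Such elements form a lattice of rank $2$ with minimum at least $1$, which leaves $O(H^{2q})$ choices. If exactly two $u_i$ agree, then $u$ is rational and has $O(H^p)$ values. One $u'_i$ is then rational, as is the product of the other two, giving $O(H^{3q})$ choices. If $u=0$, there are $O(H^{5q})$ choices for $u'$.
\end{proof}

\section{Maximal subgroups of \texorpdfstring{$W$}{W}}\label{sec:groups}

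Write $W^+$ for the kernel of the determinant on $W$, and $\pm\Gamma$ for the group generated by $\Gamma$ and $-1$. We take $r\ge2$ in types $\tB$ and $\tC$, which have the same Weyl group, and $r\ge4$ in type $\tD$.

\begin{lemma}\label{lem:groups}
Up to an automorphism of $\Phi$, every proper subgroup of $W$ is contained in a group on the following list.
\begin{enumerate}[(a)]
\item Type $\tA_{n-1}$: $S_j\times S_{n-j}$; an imprimitive group $S_m\wr S_{n/m}$; or a primitive group without reflections, which is $W^+$ if $n\le4$.
\item Type $\tB_r$: the preimage of a proper subgroup of $S_r$; $W(\tD_r)$; $W^+$; or $\pm S_r$ with $r\ge3$ odd.
\item Type $\tD_r$: the preimage of $S_j\times S_{r-j}$ or of $S_m\wr S_{r/m}$; a subgroup without reflections; or $\pm S_r$.
\item Type $\tG_2$: a proper reflection subgroup, or $W^+$.
\item Type $\tF_4$: $W(\tB_4)$; $W(\tC_4)$; $W^+$; one of two groups $W(\tD_4).3$; or $\Aut(\tA_2)\times\Aut(\tA_2)$.
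\item Type $\tE_r$: a subgroup without reflections, or the stabilizer of one of the following subsystems, whose index is shown in brackets.
\begin{align*}
\tE_6\colon\ &\tD_5\,[27],\ \tA_5\tA_1\,[36],\ \tA_2^3\,[40],\ \tD_4\,[45];\\
\tE_7\colon\ &\tE_6\,[28],\ \tA_7\,[36],\ \tD_6\tA_1\,[63],\ \tA_1^7\,[135],\ \tD_4\tA_1^3\,[315],\ \tA_5\tA_2\,[336];\\
\tE_8\colon\ &\tE_7\tA_1\,[120],\ \tD_8\,[135],\ \tA_8\,[960],\ \tE_6\tA_2\,[1120],\\
&\tD_4^2\,[1575],\ \tA_1^8\,[2025],\ \tA_2^4\,[11200],\ \tA_4^2\,[12096].
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from Jordan's theorem that a primitive group containing a transposition is symmetric. Part (b) is \cite[Theorem 3.4]{ABO}, and (d) is clear.

For (c), suppose that $\Gamma\ne W$ has primitive image in $S_r$ and contains a reflection. The image is then $S_r$. So for each pair $i\neq j$, the group $\Gamma$ contains the reflection in at least one of the roots $e_i\pm e_j$. If it contained both for one pair, it would contain both for all pairs, and would equal $W$. After changing the signs of some $e_j$, its reflections are therefore those of $S_r$. Hence $\Gamma\subseteq\pm S_r$.

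For (e), the group $W/\{\pm1\}$ is an extension of $S_3\times S_3$ by an irreducible module of order $16$, and $-1$ lies in every maximal subgroup of $W$. The maximal subgroups of $S_3\times S_3$ give three subgroups of index $2$ and two classes of index $3$. Any other maximal subgroup has order $72$ and normalizes a Sylow $3$-subgroup. It therefore preserves a long and a short subsystem $\tA_2$.

Part (f) is read off from the lists of maximal subgroups of $U_4(2){:}2$, $S_6(2)$ and $O_8^+(2){:}2$ in \cite{Atlas}. Besides $W^+$, the maximal subgroups not displayed are $3^{1+2}{:}2S_4$ in type $\tE_6$, and $\pm U_3(3){:}2$ and $\pm L_2(8){:}3$ in type $\tE_7$. These contain no reflections.
\end{proof}

\section{Counting the dominant families}\label{sec:families}

\begin{prop}\label{prop:family}
In each type there is a finite weighted homogeneous map $\beta\colon\Af^k\to\Af^r$ over $\QQ$ with the following properties.
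\begin{enumerate}[(a)]
\item The weights of $\Af^k$ are positive integers with sum $N+r-\sigma$.
\item $\Delta\circ\beta\neq0$, and $G_{\beta(c)}\ne W$ whenever $c\in\QQ^k$ and $\beta(c)$ is regular.
\item Except in type $\tA$, the Galois group of $\beta(c)$ over the function field $\QQ(c)$ fixes no nonzero vector of $V$.
\end{enumerate}
\end{prop}
\begin{proof}
In types $\tA_r,\tB_r,\tG_2,\tF_4$, let $\Gamma$ be the reflection subgroup of type $\tA_{r-1},\tD_r,\tA_2,\tB_4$ respectively, and let $\beta$ be the map $V/\Gamma\to V/W$. The generic Galois group is $\Gamma$, and the sums of the weights are $N,N,5,20$.

In types $\tD_r,\tE_6,\tE_8$, let $\beta$ be the inclusion of a coordinate subspace. We set equal to zero, respectively, the Pfaffian; the invariants of degrees $5,9$; and the invariants of degrees $2,8,14,20$. In each case the omitted degrees sum to $\sigma$. The subspace contains the $b_r$-axis. The nonzero points above that axis are regular eigenvectors of Coxeter elements \cite{Sp}, and the monodromy around its origin is a Coxeter element. This proves (c), and also that $\Delta\circ\beta\ne0$.

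In type $\tD_r$, exactly one coordinate of $x$ vanishes, so $G_b\neq W$. In types $\tE_6$ and $\tE_8$ we have $\chi(\zeta x)=\chi(x)$, where $\zeta$ is a root of unity of order $2$ and $3$ respectively. So there is a unique $w\in W$ with $wx=\zeta x$, and it has the same order as $\zeta$. Applying Galois automorphisms to this equation shows that $G_b$ normalizes $\langle w\rangle$, which is not normal in $W$. In type $\tE_8$, Springer's theory \cite{Sp} identifies the centralizer of $w$ with the complex reflection group of degrees $12,18,24,30$, which is the Witting group. It has index $2$ in the normalizer of $\langle w\rangle$.

In type $\tE_7$, the subgroup $W(\tE_6)$ has basic invariants $Q_1,Q_2,Q_5,Q_6,Q_8,Q_9,Q_{12}$ on $V$, indexed by their degrees. The $P_i$ have even degree. So on the cone $Q_1=Q_5=0$ they are polynomials in
\[
c=(Q_2,Q_6,Q_8,Q_{12},Q_9^2).
\]
These polynomials define $\beta$. The weights sum to $46$, and $G_{\beta(c)}\subseteq\pm W(\tE_6)$ for rational $c$. No root vanishes on the hyperplane $Q_1=0$. Inside that hyperplane, the quintic $Q_5=0$ has no linear component, because the $W(\tE_6)$-orbit of such a component would have at least six members. Hence $\Delta\circ\beta\ne0$. Finally, $-1$ preserves each component of the cone, so it belongs to the generic Galois group.
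\end{proof}

After rescaling $c$, we may assume that $\beta$ has coefficients divisible by any prescribed integer. Letting $c$ run through the integer points of a weighted box gives $\E_W(H)\gg H^{N+r-\sigma}$.

\section{Counting with differential forms}\label{sec:forms}

Fix $\Gamma\subseteq W$. Let $Y\subseteq V/\Gamma$ be a closed, geometrically irreducible $\QQ$-subvariety of dimension $k\ge1$ on which $\Delta$ does not vanish identically. Consider the rational points of $Y$ lying above integer points $b$ of height at most $H$. We say that $Y$ \emph{has generic exponent at most $a$} if only $O(H^a)$ of them lie outside some fixed proper closed subset.

The components of the Zariski closure of a set of rational points are geometrically irreducible. So by Noetherian induction, if $a\geq0$ and every such $Y$ has generic exponent at most $a$, then $\Gamma$ has exponent at most $a$.

If $b_{i_1},\dots,b_{i_k}$ are algebraically independent on $Y$, then the generic exponent is at most $d_{i_1}+\dots+d_{i_k}$. In particular it is at most
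\begin{equation}\label{eq:dim}
D_k=d_{r-k+1}+\dots+d_r .
\end{equation}

\subsection{A criterion}
We use the following consequence of the uniform Bombieri--Lang theorem.

\begin{theorem}[{\cite[Proposition 3.6]{BP}}]\label{thm:BL}
Let $Y'$ be a geometrically irreducible affine variety over $\QQ$ of dimension at least $2$, and let $\pi\colon Y'\to\Af^s$ be a finite morphism. Let $\psi\colon Y'\to\Af^1$ be a dominant map given by an integral linear form in the coordinates of $\pi$. Suppose that the geometric generic fibre of $\psi$ is irreducible and of general type. Then there is a proper closed subset $E\subset Y'$ such that $\psi^{-1}(t)\setminus E$ has $O(1)$ rational points, uniformly in $t\in\ZZ$.
\end{theorem}

Let $v$ be a divisorial valuation of $\CC(Y)$ with value group $\ZZ$. Let $\omega$ be a nonzero rational $\ell$-canonical form, that is, a rational section of the $\ell$th power of the canonical bundle. Put
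\[
m(v)=\max\Bigl(0,\ \max_i\frac{-v(b_i)}{d_i}\Bigr),\qquad A_\omega(v)=1+\frac{\ord_v\omega}{\ell}.
\]
On passing to a finite extension, both quantities are multiplied by the ramification index. A nonzero form $d\log y_1\wedge\dots\wedge d\log y_k$ has $A\geq0$ at every $v$.

\begin{prop}\label{prop:criterion}
Let $a\ge0$. Suppose that $A_\omega(v)\ge1$ whenever $m(v)=0$, and that $A_\omega(v)\ge-a\,m(v)$ for all other $v$. Then $Y$ has generic exponent at most $a+\epsilon$.
\end{prop}
\begin{proof}
Choose a large integer $M$, then a large common multiple $D$ of the $Md_i$, and put $h=D-\lceil aM\rceil-2$. Let $Y'=Y\times\Af^h$, with coordinates $u_j$ on the second factor. Define a finite map by
\[
\pi=\bigl(b_i,\ b_i^{D/(Md_i)},\ u_j,\ u_j^D\bigr)_{i,j}.
\]
Take a smooth projective model of $Y'$ on which $\pi$ extends to a morphism to projective space, and let $L$ be the pullback of the hyperplane at infinity. Let $\omega'$ be the $\ell$-canonical form obtained from $\omega$ and $du_1\wedge\dots\wedge du_h$. We claim that
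\begin{equation}\label{eq:eff}
\ell^{-1}\operatorname{div}\omega'+(1-1/D)L\ge0 .
\end{equation}

Consider a prime divisor with valuation $v$. Put $m=m(v)$ and $n=\max_j\max(0,-v(u_j))$. The coefficient of the divisor in $L$ is $\lambda=D\max(m/M,n)$.

If $\lambda=0$, then $v$ has a centre on $Y'$. By hypothesis $\omega$ is regular on a resolution of $Y$, so $\ord_v\omega'\ge0$.

Suppose that $\lambda>0$. The restriction of $v$ to $\CC(Y)$ is trivial or a multiple of a divisorial valuation. Write $\omega$ in logarithmic coordinates for that valuation, and write $du_j=u_j\,d\log u_j$. This gives $A_{\omega'}(v)\ge-am-hn$, so it suffices to prove that $am+hn+1\le(1-1/D)\lambda$. If $n\geq1$, the left side is at most $(aM+h+1)\lambda/D$, which is enough. If $n=0$, then $m\ge1/d_r$. The left side is then at most $(a+d_r)M\lambda/D$, which is enough for large $D$. This proves \eqref{eq:eff}.

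By Bertini's theorem, the pullback $S$ of a general hyperplane is smooth and irreducible. By adjunction and \eqref{eq:eff}, its canonical class is the sum of the big class $L|_S/D$ and an effective class. So Theorem \ref{thm:BL} applies to a general integral linear form $\psi$.

Put $U=H^{1/M}$. At a point $(y,u)$, with $y$ one of the points being counted and $u\in\ZZ^h\cap[-U,U]^h$, the value of $\psi$ is an integer of size $O(U^D)$. Hence $O(U^D)$ of these points lie outside $E$. The $y$ with $\{y\}\times\Af^h\subseteq E$ form a proper closed subset of $Y$. For any other $y$, the fibre of $E$ lies in a hypersurface of bounded degree, so $\gg U^h$ values of $u$ avoid it. The number of such $y$ is therefore $\ll U^{D-h}\le H^{a+3/M}$.
\end{proof}

\subsection{Construction of the forms}
Let $Z\subseteq V_\CC$ be a component of the preimage of $Y$, and let $\Gamma_Z$ be its stabilizer in $\Gamma$. Then $\CC(Z)/\CC(Y)$ is Galois with group $\Gamma_Z$.

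For $w\in W$ put $\rk w=\operatorname{codim}V^w$. By a \emph{rotation} we mean an element of order $3$ and rank $2$. Its \emph{plane} is the image of $w-1$ in $V^*$, and it contains a subsystem $\tA_2$. Let $N_1$ be the number of positive roots whose reflections lie in $\Gamma_Z$. Let $N_2$ be the number of other positive roots that lie in the plane of a rotation in $\Gamma_Z$. Put
\[
M_k=\sum_{i>k}(d_i-1).
\]

\begin{prop}\label{prop:forms}
The variety $Y$ has generic exponent at most $a+\epsilon$ in each of the following cases.
\begin{enumerate}[(i)]
\item $\Phi$ is simply laced and $a=k+\frac12(N+N_1)+\frac16N_2$.
\item $\Phi$ is simply laced and $a=k+\frac12(N+N_1)+\frac14M_k$.
\item $\Gamma\subseteq W^+$ and $a=k+M_k$.
\end{enumerate}
\end{prop}
\begin{proof}
For a divisorial valuation $v$ of $\CC(Z)$, let $e$ be its ramification index over $\CC(Y)$. It suffices to find a pluricanonical form $\omega$ on $Z$ with
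\begin{equation}\label{eq:need}
A_\omega(v)\ge e\ \text{ if }m(v)=0,\qquad A_\omega(v)\ge-a\,m(v)\ \text{ if }m(v)>0 .
\end{equation}
Indeed, the product of its $\Gamma_Z$-conjugates then descends to $Y$ and satisfies the hypothesis of Proposition \ref{prop:criterion}. Every linear form $y$ on $V$ has $v(y)\ge-m(v)$, because it satisfies a homogeneous integral equation over $\CC[b]$.

Let $\omega_1$ be a wedge of $k$ coordinate differentials that is nonzero on $Z$. The gradients of the $P_i$ are $W$-invariant vector fields of degrees $d_i-1$, and they form a basis wherever $\delta\ne0$. So we may contract the volume form of $V$ with $r-k$ of them to obtain a $k$-form $\omega_2$ that is nonzero on $Z$. It satisfies $w^*\omega_2=\det(w)\,\omega_2$. Writing $dy=y\,d\log y$ for the coordinates gives
\[
A_{\omega_1}(v)\ge-k\,m(v),\qquad A_{\omega_2}(v)\ge-(k+M_k)\,m(v).
\]
Let $\delta_1$ and $\delta_2$ be the products of the roots counted by $N_1$ and $N_2$. In the three cases we take for $\omega$ a suitable integral power of
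\[
\delta^{1/2}\delta_1^{1/2}\delta_2^{1/6}\,\omega_1,\qquad
\delta^{1/2}\delta_1^{1/2}\,\omega_1^{3/4}\omega_2^{1/4},\qquad \omega_2 .
\]
The second condition in \eqref{eq:need} is then clear.

Now let $m(v)=0$. All polynomial functions and forms are then regular at $v$, so $A_{\omega_1}(v),A_{\omega_2}(v)\ge1$. The inertia group is generated by an element $w\in\Gamma_Z$ of order $e$, which acts on the cotangent line of $v$ by a primitive $e$th root of unity $\zeta$. If $w$ multiplies a function by $\zeta^j$, then the valuation of that function is congruent to $j$ modulo $e$. The same holds for the quantity $A$ attached to a $k$-form. Hence
\begin{equation}\label{eq:even}
A_{\omega_2}(v)\ge e\quad\text{if }\det w=1 .
\end{equation}
This proves (iii).

Choose coordinates with $w^*y_j=\zeta^{-a_j}y_j$ and $0\le a_j<e$. Then $w$ multiplies $\partial P_i/\partial y_j$ by $\zeta^{a_j}$, so this derivative has valuation at least $a_j$. The Jacobian of $\chi$ on $V$ is a multiple of $\delta$, and the eigenvalues of $w$ are stable under inversion. Therefore
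\[
v(\delta)\ge\sum_j a_j=\tfrac12\, e\rk w .
\]
So $1+\frac12v(\delta)\ge e$ if $\rk w\ge4$, and trivially if $w=1$.

In the remaining cases $w$ lies in a parabolic subgroup of rank $\rk w\le3$. As $\Phi$ is simply laced, $w$ is a Coxeter element of type $\tA_1$, $\tA_1^2$, $\tA_2$, $\tA_1^3$, $\tA_3$ or $\tA_2\tA_1$. The corresponding values of $e$ are $2,2,3,2,4,6$. We get $1+\frac12v(\delta)\ge e$ except in types $\tA_1$, $\tA_2$ and $\tA_2\tA_1$, where we may fall short by $\frac12$.

In types $\tA_1$ and $\tA_2\tA_1$, a power of $w$ is a reflection. Its root vanishes at $v$, so the factor $\delta_1^{1/2}$ makes up the difference. In type $\tA_2$, the three positive roots in the plane of $w$ vanish at $v$. In case (i), the factor $\delta_1^{1/2}\delta_2^{1/6}$ therefore contributes at least $\frac12$. In case (ii), \eqref{eq:even} gives an additional $\frac14(3-1)=\frac12$.
\end{proof}

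\section{Counting in each type}\label{sec:types}

We now prove the upper bound in Theorem \ref{thm:W} by going through Lemma \ref{lem:groups}. The labels (i), (ii), (iii) refer to Proposition \ref{prop:forms}. Because of the $\epsilon$ there, we use them only when they give a strict inequality.

\subsection{The classical types}
We must show that each group has exponent at most $N$.

\subsubsection*{Type $\tA_{n-1}$}
By Lemma \ref{lem:param}, $S_j\times S_{n-j}$ has exponent at most $N-j(n-j)+n-1\le N$.

Transpositions and $3$-cycles in $S_m\wr S_{n/m}$ act within one block. So (i) gives $a\le N+n-1-n(n-m)/4$, which is less than $N$ if $n-m\ge4$. The remaining cases are $(n,m)=(6,3)$ and $(4,2)$, and we apply Lemma \ref{lem:two} with $\Gamma_0=S_m\times S_m$. In the first case the degrees are $1,2,2,3,3$, giving $14<N$. In the second, $e_+=2$ and the odd degrees are $1,2$, giving $6=N$.

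For a group without reflections, (ii) gives
\[
a=\tfrac34N+k-\tfrac18k(k+1)\le\tfrac34N+\tfrac32,
\]
which is less than $N$ for $n\ge5$. For $n=3,4$ the group is $W^+$. Then $D_1=n\le N$, and for $k\ge2$, (iii) gives $a=N-k(k-1)/2$.

\subsubsection*{Types $\tB_r$ and $\tC_r$}
Here $N=r^2$, and $b$ corresponds to the polynomial $\prod(t-x_i^2)$, whose roots are $O(H^2)$. There are $O(H^2)$ choices for its trace. After a translation, the result for type $\tA_{r-1}$ shows that its Galois group differs from $S_r$ in $O(H^{r^2-r+2})$ cases.

The group $W(\tD_r)$ has exponent at most $r^2$ by Lemma \ref{lem:param}. For $W^+$ we have $D_1=2r\le r^2$, and for $k\ge2$, (iii) gives $a=r^2-k(k-1)$. For $\pm S_r$, Lemma \ref{lem:two} gives $8$ when $r=3$, and at most $r(r+3)/2$ when $r\geq5$.

\subsubsection*{Type $\tD_r$}
Here $N=r(r-1)$. For the preimage of $S_j\times S_{r-j}$ with $j\le r/2$, apply Lemma \ref{lem:two} with $\Gamma_0=W(\tD_j)\times W(\tD_{r-j})$. The odd degrees are $j$ and $r-j$, and $e_+=N-2j(r-j)$. Since $r<2j(r-j)$ and $2(r-j)\le2j(r-j)$, the exponent is at most $N$.

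In the preimage of $S_m\wr S_{r/m}$, the $r(r-m)$ positive roots joining different blocks are counted by neither $N_1$ nor $N_2$. So (i) gives $a\le N+r-r(r-m)/2$, which is less than $N$ unless $(r,m)=(4,2)$. In that case the group permutes the squares of the four roots $e_1\pm e_2$, $e_3\pm e_4$ through the Klein four-group. Their span has a basis $u_0,\dots,u_3$ such that $u_0$, the $u_i^2$ and $u_1u_2u_3$ are invariant. If $u_1u_2u_3\ne0$, the divisor bound gives $O(H^{2+6+\epsilon})$ possibilities. Otherwise there are $O(H^{2+4+4})$. Both exponents are below $N=12$.

For a group without reflections, (i) gives $a\le k+\frac23N$. This is less than $N$ unless $k=r=4$, in which case (ii) gives $a=10$. For $\pm S_r$, Lemma \ref{lem:two} gives $r(r+3)/2\le N$ when $r\ge5$. When $r=4$ we have $e_+=6$ and odd degrees $1,3$, giving $12=N$.

\begin{rem}
In types $\tB_r$ and $\tC_r$ with $r\geq3$, each group on the list other than $W(\tD_r)$ has exponent at most $r^2-1$. So does each proper subgroup of $W(\tD_r)$, by the result for type $\tD_r$ (with $\tD_3=\tA_3$). Together with Section \ref{sec:elements}, this proves the statement on Hamiltonian matrices in the introduction.
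\end{rem}

\subsection{Types \texorpdfstring{$\tG_2$ and $\tF_4$}{G2 and F4}}
The required exponents are $5$ and $20$. Lemma \ref{lem:param} deals with the reflection groups on the list, including $\Aut(\tA_2)^2$, for which it gives $16$.

In type $\tG_2$, regard $x$ as the triple of roots of $t^3+ut+u'$, so that $u$ and $s=u'^2$ are basic invariants. If $G_b\subseteq W^+$, then $s(-4u^3-27s)$ is a square $y^2$. That is,
\[
(27s+2u^3)^2+27y^2=4u^6 .
\]
For each $u$ this has $O(H^\epsilon)$ solutions, so $W^+$ has exponent at most $2+\epsilon$.

In type $\tF_4$, a group $W(\tD_4).3$ has invariants of degrees $2$ and $6$. It also permutes cyclically three quartic invariants of $W(\tD_4)$ with sum zero. Their values are the roots of a cubic $t^3+ut+u'$ with $u\ll H^8$ and $y^2+27u'^2=-4u^3$ for some rational $y$. The exponent is therefore at most $16+\epsilon$. For $W^+$ we have $D_2=20$, and (iii) gives $a\le14$ for $k\ge3$.

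\subsection{Type \texorpdfstring{$\tE_6$}{E6}}
The required exponent is $28$. For a group without reflections, (ii) gives $a=18+k+M_k/4\le27.75$ for every $k$. The stabilizers of $\tD_5$ and $\tA_5\tA_1$ are reflection groups, with exponents at most $26$ and $22$.

For $\Psi=\tD_4$ or $\tA_2^3$, the stabilizer is an extension of $S_3$ by $W(\Psi)$. Choose the basic invariants of $W(\Psi)$ to span a representation of this $S_3$.

For $\tD_4$, the representation consists of invariants of degrees $2,6$ and two copies of the standard representation, in degrees $1$ and $4$. Lemma \ref{lem:triples} gives the exponent $8+\max(13,13,20)=28$.

For $\tA_2^3$, the group $S_3$ permutes the three factors. We get an invariant of degree $2$, a form of degree $3$ whose square is invariant, and standard representations in degrees $2$ and $3$. The exponent is at most $8+\max(16,11,15)=24$.

\subsection{Type \texorpdfstring{$\tE_7$}{E7}}
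The required exponent is $46$. For a group without reflections we have $D_3=44$, and (ii) gives $a=31.5+k+M_k/4\le45.75$ for $k\ge4$.

The stabilizer of $\tE_6$ is $\pm W(\tE_6)$. Here $e_+=28$ and the odd degrees are $1,5,9$, so Lemma \ref{lem:two} gives $46$. The same lemma gives $43$ for $\tA_7$ and $31$ for $\tA_5\tA_2$. Lemma \ref{lem:param} gives $38$ for $\tD_6\tA_1$. It gives $40$ for $\tD_4\tA_1^3$, whose automorphism group is $W(\tF_4)\times W(\tB_3)$.

The stabilizer of $\tA_1^7$ permutes the seven factors as $L_3(2)$ permutes the Fano plane, so it induces no transposition or $3$-cycle. Thus $N_1\le7$ and $N_2=0$, and (i) gives $a\le42$.

\subsection{Type \texorpdfstring{$\tE_8$}{E8}}
Let $\Lambda\subset\Af^8$ be the subspace on which the invariants of degrees $2,8,14,20$ vanish. It contains $16H^{84}+O(H^{72})$ regular integer points of height at most $H$, and all of them are exceptional by Section \ref{sec:families}. We show that the exceptional points outside $\Lambda$ number $O(H^{84-1/6+\epsilon})$.

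Lemma \ref{lem:param} gives the exponents $72$ and $64$ for $\tE_7\tA_1$ and $\tD_8$. Lemma \ref{lem:two} gives $53$ and $59$ for $\tA_8$ and $\tE_6\tA_2$. It gives $68$ for $\tD_4^2$, whose automorphism group is $W(\tF_4)\wr S_2$. The automorphism groups of $\tA_1,\tA_2,\tA_4$ have systems of parameters with degree sums $2,8,22$. So the remark after Lemma \ref{lem:param} gives $72$, $80$ and $66$ for $\tA_1^8$, $\tA_2^4$ and $\tA_4^2$.

For a group without reflections we have $D_3=74$, and (ii) gives $a\le82.75$ for $k\ge5$. For $k=4$, (i) gives $a\le84$, so the case of equality has to be examined. The following lemma completes the proof of Theorem \ref{thm:W}.

\begin{lemma}
In type $\tE_8$, suppose that $\Gamma$ has no reflections and $k=4$. Then either $Y$ lies above $\Lambda$, or it has generic exponent at most $84-\frac16+\epsilon$.
\end{lemma}
\begin{proof}
If the quadratic invariant is nonconstant on $Z$, it belongs to a transcendence basis, and the generic exponent is at most $2+D_3=76$. If $N_2<120$, the result follows from (i). So we may assume that the quadratic invariant is constant on $Z$, and that every root lies in the plane of a rotation in $\Gamma_Z$.

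Suppose that $Z$ is not an affine linear subspace. Its tangent space is then not constant. So there are two wedges $\eta,\eta'$ of four coordinate differentials, nonzero on $Z$, whose ratio $\phi$ is nonconstant. For suitable coordinates $y_1,y_2,y_3$, the $3$-canonical form
\[
\Omega=\eta\otimes\eta'\otimes(d\log\phi\wedge dy_1\wedge dy_2\wedge dy_3)
\]
is nonzero. The quantity $A_\Omega$ is the average of those of the three factors, so $A_\Omega(v)\ge-\frac{11}3m(v)$.

We claim that $A_\Omega(v)\ge1$ when $m(v)=0$. If $v(\phi)=0$, all three factors are regular. If $v(\phi)\ne0$, one of $\eta,\eta'$ vanishes, while the third factor has at most a simple pole. So $\Omega^{1/3}$ can replace $\omega_1$ in the proof of (i), and this gives $a\le84-\frac13$.

There remains the case in which $Z$ is affine linear. Since the quadratic invariant is constant on $Z$, the direction of $Z$ is a maximal isotropic subspace and is orthogonal to $Z$. So $Z$ equals its direction. The invariant form is definite on $V_\RR$, and hence $V_\CC=Z\oplus\overline Z$.

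Let $\zeta=e^{2\pi i/3}$, and let $u$ be the real orthogonal map that acts by $\zeta$ on $Z$ and by $\overline\zeta$ on $\overline Z$. It commutes with $\Gamma_Z$. It therefore preserves the plane of every rotation in $\Gamma_Z$ and turns that plane through $120^\circ$, permuting the roots in it. These planes contain all the roots, so $u\in\Aut(\tE_8)=W$. For $x\in Z$ we now have $P_i(x)=P_i(ux)=\zeta^{d_i}P_i(x)$. Hence $\chi(Z)\subseteq\Lambda$.
\end{proof}

\section{Counting elements of \texorpdfstring{$\g$}{g}}\label{sec:elements}

Throughout this section $b\in\ZZ^r$ is regular and $\Ht b\ll H$. Put $O_b=\chi^{-1}(b)\subset\g$, and
\[
R_b(H)=\#\{X\in O_b(\ZZ):\|X\|\le H\}.
\]

Let $\kappa\colon\Af^r\to\g$ be the Kostant section of $\chi$, normalized so that $\kappa(0)\in\g(\ZZ)$. The map $(g,b)\mapsto g\kappa(b)$ is smooth over $\QQ$ \cite{Ko}. Fix a sufficiently divisible integer $n_0$. Then this map is smooth over $\ZZ[1/n_0]$, and $\kappa(n_0\ZZ^r)\subset\g(\ZZ)$. Moreover, for $p\nmid n_0\Delta(b)$, the reduction of $O_b$ modulo $p$ is a smooth orbit whose stabilizer is a torus. Call such a prime $p$ \emph{split for $b$} if $b\bmod p\in\chi(V(\FF_p))$.

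\begin{prop}\label{prop:upper}
We have $R_b(H)\ll H^{N+\epsilon}$, uniformly in $b$.
\end{prop}

\begin{prop}\label{prop:lower}
Suppose that $b\in n_0\ZZ^r$, that $V^{G_b}=0$, and that at least $(\log H)^3$ primes up to $(\log H)^4$ are split for $b$. Then
\[
R_b\bigl(H(\log H)^C\bigr)\gg H^{N-\epsilon}
\]
for a constant $C$ independent of $b$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\dim\g=2N+r$, the upper bound follows from Theorem \ref{thm:W} and Proposition \ref{prop:upper}.

In type $\tA_r$, the lower bound comes from the matrices that preserve a fixed rational line. These form a subspace of codimension $r$ whose general element is regular semisimple.

In the other types, take $\beta$ from Proposition \ref{prop:family}, with coefficients divisible by $n_0$. Let $c$ run through the $\asymp H^{N+r-\sigma}$ integer points of weighted height at most $H$, and put $b=\beta(c)$. By Hilbert's irreducibility theorem, almost all $c$ give a regular $b$ with $V^{G_b}=0$.

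Apply the Lang--Weil estimate to a geometric component of $\Af^k\times_{\Af^r}V$. For each $p$ in a set of primes of positive density, it shows that $p$ is split for $\beta(c)$ for $\gg p^k$ classes $c\bmod p$. The residues of $c$ modulo distinct primes up to $(\log H)^4$ are pairwise independent, with negligible error. So by Chebyshev's inequality, almost all $c$ satisfy the hypotheses of Proposition \ref{prop:lower}. As $\beta$ has bounded fibres, we obtain $\E_\g(H(\log H)^C)\gg H^{2N+r-\sigma-\epsilon}$.
\end{proof}

\subsection{The mass formula}
Let $\mu_v$ be the measure on $O_b(\QQ_v)$ attached to the invariant form $dX/d\chi$. Let $L(s)=\prod_pL_p(s)$ be the Artin $L$-function of $G_b$ acting on $V$, and let $\ell_b$ be its leading coefficient at $s=1$. Let $\Ad$ denote the adeles of $\QQ$, and put
\[
\mu=\mu_\infty\prod_pL_p(1)^{-1}\mu_p .
\]
Let $\mathcal B\subset\g(\Ad)$ be the product of $\g(\widehat\ZZ)$ with the ball of radius $C_0H$, where $C_0$ is a large constant.

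\begin{lemma}\label{lem:local}
We have $\ell_b=H^{o(1)}$ and $\mu(O_b(\Ad)\cap\mathcal B)\ll H^{N+\epsilon}$. If $b\in n_0\ZZ^r$, then
\[
\mu\bigl((\GG(\RR)\times\GG(\widehat\ZZ))\kappa(b)\cap\mathcal B\bigr)\gg H^{N-\epsilon}.
\]
\end{lemma}
\begin{proof}
By Artin induction, a bounded power of $L(s)$ is a product of bounded powers of Dedekind zeta functions. The fields involved have bounded degree and discriminant $H^{O(1)}$. So the first claim follows from the Brauer--Siegel theorem.

If $p\nmid n_0\Delta(b)$, then Lang's theorem and Hensel's lemma show that $O_b(\ZZ_p)$ is a single $\GG(\ZZ_p)$-orbit, and that
\[
L_p(1)^{-1}\mu_p(O_b(\ZZ_p))=p^{-\dim\g}\#\GG(\FF_p)=1+O(p^{-2}).
\]
At the other primes $L_p(1)\asymp1$. A bounded factor at each of them changes the product by $H^{o(1)}$. At the real place, rescaling by $H$ produces a factor $H^{\dim\g-\sum d_i}=H^N$ and puts $b$ in a compact set. So it suffices to bound each remaining local measure above and below by constants.

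For a fixed place, the upper bound is Harish-Chandra's theorem that normalized orbital integrals are bounded \cite{HC1,HC2}. For uniformity in $p$ we use \cite[Theorem A]{CGH}. It applies to a flat map between smooth varieties whose fibres are reduced with rational singularities. It states that, for all large $p$ and all $j$, the fibres modulo $p^j$ have $O(p^{jd})$ points, where $d$ is the relative dimension. The map $\chi$ has these properties: this follows from \cite{Ko}, from the rationality of the singularities of the nilpotent cone \cite{He}, and from \cite{El} together with homogeneity. Thus $\mu_p(O_b(\ZZ_p))\ll1$ uniformly.

For the lower bound at a fixed place, note that $(g,b)\mapsto g\kappa(b)$ is a submersion and that $b$ ranges over a compact set. At the real place we also use that $H^{-1}\kappa(b)$ is $\GG(\RR)$-conjugate to the value of $\kappa$ at the rescaled $b$. For $p\nmid n_0$, the stabilizer of $\kappa(b)$ modulo $p$ has dimension $r$ and bounded degree. So its $\GG(\FF_p)$-orbit has $\gg p^{2N}$ points. By smoothness, every point of $O_b(\ZZ_p)$ above one of them lies in $\GG(\ZZ_p)\kappa(b)$. This orbit therefore has measure $\gg1$.
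\end{proof}

Let $X_0\in O_b(\QQ)$ have centralizer $\TT$. Give $[\GG]=\GG(\QQ)\backslash\GG(\Ad)$ and $[\TT]=\TT(\QQ)\backslash\TT(\Ad)$ their Tamagawa measures. The quotient measure on $\TT(\Ad)\backslash\GG(\Ad)$ corresponds to $\ell_b\mu$ under $g\mapsto g^{-1}X_0$. So for a function $\psi\ge0$ on $[\GG]$, unfolding gives
\begin{multline}\label{eq:mass}
\int_{[\GG]}\psi(g)\,\#\{X\in\GG(\QQ)X_0:g^{-1}X\in\mathcal B\}\,dg\\
=\ell_b\int_{\GG(\Ad)X_0\cap\mathcal B}\Bigl(\int_{[\TT]}\psi(tg)\,dt\Bigr)d\mu(g^{-1}X_0).
\end{multline}
There are only finitely many possibilities for the action of $G_b$ on the characters of $\TT$. Hence the Tate--Shafarevich group of $\TT$ has bounded order, and by Ono's formula \cite{On} the norm-one part of $[\TT]$ has volume $\asymp1$. In particular, each $\GG(\Ad)$-orbit contains $O(1)$ orbits of $\GG(\QQ)$ on $O_b(\QQ)$.

We equip each representation of $\GG$ with a $\GG(\ZZ)$-stable lattice having a basis of weight vectors, and with the corresponding norms. For a rational line $\QQ u$ and $x\in\GG(\Ad)$, put $\Ht_x(u)=\prod_v\|x_v^{-1}u\|_v$.

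\begin{lemma}\label{lem:proj}
Fix a representation of $\GG$. Let $X\in O_b(\ZZ)$ have norm $H^{O(1)}$. Then each projection onto a weight space of the centralizer of $X$ can be written as $A/a$, where $a$ and the entries of $A$ are integers of the splitting field, all of whose conjugates are $H^{O(1)}$.
\end{lemma}
\begin{proof}
The kernel of $\ad X$ is spanned by integer vectors of norm $H^{O(1)}$. Some bounded integer combination $X'$ of them separates the weights. The projection for the weight $\xi$ is $\prod_{\xi'\neq\xi}(X'-\xi'(X'))/(\xi(X')-\xi'(X'))$.
\end{proof}

\subsection{The upper bound}
\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $\Omega$ be the product of $\GG(\widehat\ZZ)$ with a small compact neighbourhood of the identity in $\GG(\RR)$. Let $\psi$ be the indicator function of its image in $[\GG]$. Summed over the rational orbits in $O_b(\QQ)$, the left side of \eqref{eq:mass} is $\gg R_b(H)$. By Lemma \ref{lem:local}, it suffices to show that the inner integral on the right is $O((\log H)^r)$. This is clear if $\TT$ is anisotropic.

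In general, let $\xi$ belong to a basis of the rational characters of $\TT$. We may take $\xi$ from a fixed finite set of weights. In the irreducible representation with extreme weight $\xi$, the $\xi$-weight space of $\TT$ is a rational line $\QQ u$.

Suppose that $tg=\gamma y$ with $\gamma\in\GG(\QQ)$ and $y\in\Omega$. Then $X=\gamma^{-1}X_0=yg^{-1}X_0$ is integral of norm $O(H)$. The vector $\gamma^{-1}u$ spans a weight space of its centralizer. By Lemma \ref{lem:proj},
\[
1\ll\Ht_y(\gamma^{-1}u)\ll H^{O(1)}.
\]
But this height equals $\Ht_{tg}(u)=|\xi(t)|_{\Ad}^{-1}\Ht_g(u)$. So for fixed $g$, the quantity $\log|\xi(t)|_\Ad$ is confined to an interval of length $O(\log H)$. This gives the required bound.
\end{proof}

\subsection{The lower bound}
We show that $[\TT]g$ spends most of its time low in the cusp. We follow Linnik \cite{Li} in moving along the orbit by means of split primes, and we use a height function in the manner of Eskin and Margulis \cite{EM}.

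Let $\alpha_i$ be the simple roots and $\varpi_i$ the fundamental weights. Define $\rho^\vee\in V$ by $\alpha_i(\rho^\vee)=1$ for all $i$, and put $h_i=\varpi_i(\rho^\vee)>0$. Let $u_i$ be a primitive highest weight vector in the $i$th fundamental representation. Define
\[
f_u(x)=-h_i^{-1}\log\Ht_x(u)\quad\text{for }u\in\GG(\QQ)u_i,\qquad F(x)=\sup_{i,u}f_u(x).
\]
The function $F$ is defined on $[\GG]$.

By reduction theory \cite{PR}, each $x\in\GG(\Ad)$ can be written as $\gamma y$ with $\gamma\in\GG(\QQ)$ and $y$ \emph{reduced}. This means that $y_p\in\GG(\ZZ_p)$ for all $p$, and that $\exp(-\nu)y_\infty$ lies in a fixed compact set, for some $\nu\in V_\RR$ with every $\alpha_i(\nu)\ge-O(1)$.

\begin{lemma}\label{lem:red}
There is a constant $c>0$ with the following property. If $y$ is reduced, then $1+|\nu|\asymp1+|F(y)|$, and
\[
f_u(y)\le(1-c)F(y)+O(1)
\]
for every $u$ not proportional to one of $u_1,\dots,u_r$.
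\end{lemma}
\begin{proof}
For a primitive integer vector $u$ we have $\Ht_y(u)\asymp\|\exp(-\nu)u\|$. Thus $h_if_{u_i}(y)=\varpi_i(\nu)+O(1)$, and so $\varpi_j(\nu)\le\varpi_j(\rho^\vee)F(y)+O(1)$ for all $j$.

A vector $u$ of the $i$th representation that is not proportional to $u_i$ has a nonzero component of weight at most $\varpi_i-\alpha_i$. Therefore
\[
h_if_u(y)\le(\varpi_i-\alpha_i)(\nu)+O(1)\le(\varpi_i-\tfrac12\alpha_i)(\nu)+O(1).
\]
In particular $F(y)=\max_i\varpi_i(\nu)/h_i+O(1)$, which proves the first claim. The weight $\varpi_i-\frac12\alpha_i$ is a nonnegative combination of the $\varpi_j$. So the right side above is at most $(h_i-\frac12)F(y)+O(1)$, which proves the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Take $X_0=\kappa(b)$. Its centralizer $\TT$ is anisotropic. Fix $g\in\GG(\RR)\times\GG(\widehat\ZZ)$ with $g^{-1}X_0\in\mathcal B$. Put $J=C_1\log\log H$, where $C_1$ is a large constant. We will show that
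\begin{equation}\label{eq:half}
F(tg)\le3J\quad\text{for at least half of all }t\in[\TT].
\end{equation}

Let $x\in\TT(\Ad)g$, and write $x=\gamma y$ with $y$ reduced. The element $X=\gamma^{-1}X_0=yg^{-1}X_0$ is integral, and its component in the root space of $-\alpha$ is $O(He^{-\alpha(\nu)})$. Suppose that some $\alpha_i(\nu)$ exceeded $\log H$ by a large constant. Then $X$ would lie in the $i$th maximal parabolic subalgebra, and its centralizer would have a nontrivial rational character. This is impossible. Hence $\nu\ll\log H$, the function $F$ is bounded on the orbit, and $\|X\|\le H^{O(1)}$.

Fix a cocharacter $\lambda$ of the split torus that pairs nontrivially with every weight $w\varpi_i$, $w\in W$. Let $p\le(\log H)^4$ be split for $b$. By Hensel's lemma, the single orbit $O_b(\ZZ_p)$ meets $V(\ZZ_p)$. So $X_0\in k_pV(\ZZ_p)$ for some $k_p\in\GG(\ZZ_p)$. Put $t_p=k_p\lambda(p)k_p^{-1}\in\TT(\QQ_p)$. Since $x_p^{-1}t_px_p=g_p^{-1}t_pg_p$ lies in $\GG(\ZZ_p)\lambda(p)\GG(\ZZ_p)$, we have
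\begin{equation}\label{eq:lip}
f_u(t_px)-f_u(x)\ll\log p\quad\text{for all }u .
\end{equation}

We claim that, for all but $O(\log H)$ of these primes,
\begin{equation}\label{eq:drop}
f_{\gamma u_i}(t_px)\le f_{\gamma u_i}(x)-h_i^{-1}\log p\qquad(1\le i\le r).
\end{equation}
Decompose $u_i=\sum_\xi u_{i,\xi}$ into weight vectors for the centralizer of $X$, and let $\Sigma$ be the set of weights that occur. The closure of the torus orbit of the line through $u_i$ contains a fixed point of the flag variety. So $\Sigma$ contains an extreme weight. The Galois orbit of that weight lies in $\Sigma$, and its sum is zero because the torus is anisotropic. Hence some $\xi\in\Sigma$ pairs positively with the cocharacter that defines $\gamma^{-1}t_p\gamma$.

By Lemma \ref{lem:proj}, there is a nonzero integer of size $H^{O(1)}$ such that, at primes not dividing it, all the projections are integral and all nonzero $u_{i,\xi}$ are primitive. For such $p$ we get $\|\gamma^{-1}t_p^{-1}\gamma u_i\|_p\ge p$. This norm is the ratio $\Ht_{t_px}(\gamma u_i)/\Ht_x(\gamma u_i)$, which proves \eqref{eq:drop}.

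Now combine \eqref{eq:lip}, \eqref{eq:drop} and Lemma \ref{lem:red}. If $C_1$ is large, then $F(t_px)\le F(x)+J$ always. If also $F(x)\geq J$, then $F(t_px)\le F(x)-c'$ for all but $O(\log H)$ of the primes, where $c'>0$ is a constant. Put $F_+=\max(F-2J,0)$. Averaging over the split primes, of which there are at least $(\log H)^3$, we obtain
\[
\operatorname*{avg}_p\bigl(F_+(t_px)-F_+(x)\bigr)\le-\tfrac12c'\,\mathbf 1_{F(x)>3J}+O\bigl(J(\log H)^{-2}\bigr).
\]
Integrate this over $x\in[\TT]g$. The left side integrates to zero, by the invariance of Haar measure. This proves \eqref{eq:half} for large $H$.

Finally, apply \eqref{eq:mass} with $\psi$ the indicator function of $\{F\le3J\}$. By \eqref{eq:half} and Lemma \ref{lem:local}, the right side is $\gg H^{N-\epsilon}$. On the left we may take $g=y$ reduced, and then $\nu\ll J$ by Lemma \ref{lem:red}. So every $X$ counted there is integral and has norm at most $H(\log H)^C$. Since $[\GG]$ has finite volume, the left side is $\ll R_b(H(\log H)^C)$.
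\end{proof}

\end{document}
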